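\documentclass[12pt, a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{The sign-sequence constant of the max norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The sign-sequence constant $SS(L)$ of a finite-dimensional real normed space $L$ is the smallest radius within which the partial sums of any sequence from the unit ball can be kept by a suitable choice of signs.

We prove that $SS(\ell_\infty^d)=O(\sqrt d\log d)$, which implies the same bound for the Steinitz constant. The previous bounds were linear in $d$. The result comes from an estimate for all uniformly smooth norms, which gives $SS(\ell_p^d)=d^{1/2+o(1)}$ for every $2\le p\le\infty$.
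\end{abstract}

\section{Introduction}

In this paper $L$ is a real normed space of dimension $d\ge2$ with unit ball $B$, and logarithms are natural.

The sign-sequence constant $SS(L)$ is the infimum of the numbers $r$ with the following property: every finite sequence $v_1,\ldots,v_n\in B$ has signs $\varepsilon_t\in\{-1,+1\}$ for which $\|\varepsilon_1v_1+\ldots+\varepsilon_tv_t\|\le r$ for all $t\le n$. The Steinitz constant $S(L)$ is defined in the same way, except that the vectors sum to zero and one chooses their order instead of their signs. By a theorem of Chobanyan \cite{Cho}, $S(L)\le SS(L)$.

For an arbitrary norm, $S(L)\le d$ by Grinberg and Sevast'yanov \cite{GS}, and $SS(L)\le 2d-1$ by B\'ar\'any and Grinberg \cite{BG}. Lund and Magazinov \cite{LM} found the sharp bounds in dimension two: $SS(L)\le2$, with equality for the max norm, and $SS(\ell_2^2)=\sqrt3$. They also showed that their admissible sets cannot give a bound sublinear in $d$ for the Euclidean norm or the max norm. For both norms the order $\sqrt d$ has long been conjectured; see \cite{Bar,BN}.

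Much is known when the bound may depend on $n$. In the max norm, Spencer \cite{Spe} obtained $O(\sqrt d)$ for $n=d$, and a theorem of Banaszczyk \cite{Ban12} gives $O(\sqrt{d\log(dn)})$ in general. In the Euclidean norm, Banaszczyk obtained $O(\sqrt d+\sqrt{\log n})$. Building on the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, a recent preprint of OpenAI \cite{OAI} removes the second term, so that $SS(\ell_2^d)=O(\sqrt d)$. By comparison of norms, this gives $SS(\ell_p^d)=O(d^{1-1/p})$ for $p\ge2$, which is still linear for the max norm. The bound $SS(\ell_\infty^d)=O(\sqrt d)$ would follow from the prefix version of the Koml\'os conjecture, but Kintali has shown that version to be false; see \cite{Hol}. We know of no earlier proof that $SS(\ell_\infty^d)$ or $S(\ell_\infty^d)$ is $o(d)$. Our results are as follows.

\begin{thm}\label{thm:smooth}
There is an absolute constant $C$ with the following property. If $1<q\le2$, $K\ge1$ and
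\begin{equation}\label{eq:smooth}
\|x+y\|^q+\|x-y\|^q\le2\|x\|^q+2K^q\|y\|^q\qquad(x,y\in L),
\end{equation}
then
$$SS(L)\le CK(d\log d)^{1/q}.$$
\end{thm}

\begin{thm}\label{thm:max}
There is an absolute constant $C$ such that, for $2\le p\le\infty$,
$$\sqrt{d/2}\le SS(\ell_p^d)\le C\sqrt{\min\{p,\log d\}\,d\log d}.$$
In particular,
$$S(\ell_\infty^d)\le SS(\ell_\infty^d)\le C\sqrt d\,\log d.$$
\end{thm}

Thus, for every $p>2$, the exponent $1-1/p$ drops to its optimal value $1/2$. The lower bound is classical and is recalled in Section \ref{sec:lower}. We do not reach the conjectured $O(\sqrt d)$ for the max norm: a factor $\log d$ remains. For $p=2$ our bound is weaker than that of \cite{OAI}, which we do not use.

The proofs rest on two notions, \textit{trapping strategies} and \textit{flat intervals}. The first is a convex counterpart of the trapping families of \cite{LM}. The second allows an induction on dimension, whose effect is to replace a union bound over $n$ partial sums by one over $d^{O(d)}$ events.

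Several ingredients have earlier sources. Lemma \ref{lem:step} is a version for convex functions of Banaszczyk's transformation of convex bodies \cite{Ban98}, which he applied to partial sums in \cite{Ban12}. Non-Gaussian densities were used with this transformation in \cite{GFL}, and Ercan \cite{Erc} compares convex costs of signed sums with their averages under a reference measure. Part of each step is reserved for a correction in \cite{OAI}, as it is here. Lemma \ref{lem:drift} combines Blackwell's idea of steering a vector by half-spaces \cite{Bla} with the Metropolis rule \cite{Met}.

\section{Trapping strategies}

Let $X$ be a Euclidean space with norm $|\cdot|$ and unit ball $B_X$. Let $I$ be a finite interval of integers, and let $v_t\in X$ for $t\in I$. For a subinterval $J\subseteq I$, possibly empty, we regard $\R^J$ as a subspace of $\R^I$. For $z\in\R^I$ put
$$\Sigma_Jz=\sum_{t\in J}z_tv_t,\qquad \Sigma z=\Sigma_Iz,\qquad
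[z]=\max\Big\{\max_t|z_t|,\ \max_J|\Sigma_Jz|\Big\},$$
where the last maximum is over all subintervals.

Consider the following game, in which all the vectors are known in advance. At time $t$ we choose a \textit{control} $u_t\in\R$, and then an opponent chooses a \textit{noise} $\xi_t\in[-1,1]$. A \textit{strategy} on $J$ specifies each $u_t$, $t\in J$, as an arbitrary function of the earlier noise. The vectors $\zeta=u+\xi\in\R^J$ that can result are its \textit{plays}. The \textit{positions} of a play started at $x$ are $x$ and the points $x+\sum_{s\le t}\zeta_sv_s$. Strategies that are run together always receive the same noise.

Let $F$ be a convex $1$-Lipschitz function on $X$. A strategy is \textit{$b$-trapping from $x$} if, in every play started at $x$, all controls satisfy $|u_t|\le b$ and all positions lie in $\{F\le b\}$. Two properties are immediate.
\begin{enumerate}
\item[(T1)] A convex combination of $b$-trapping strategies is $b$-trapping from the corresponding combination of their starting points.
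\item[(T2)] Moving the starting point by at most $\delta$ increases $b$ by at most $\delta$. So does adding to the controls a vector $z$ with $[z]\le\delta$, provided that each $z_t$ is determined by the noise before time $t$.
\end{enumerate}

\begin{lem}\label{lem:signs}
If there is a $2$-trapping strategy from $0$ on $I$, then there are signs $\varepsilon_t$ such that $F(\sum_{s\le t}\varepsilon_sv_s)\le2$ for all $t\in I$.
\end{lem}

\begin{proof}
If $|u_t|\le2$, then $[u_t-1,u_t+1]$ contains $1$ or $-1$. So the opponent can make every $\zeta_t$ a sign.
\end{proof}

We now fix the parameters. Let $C_0$ be a sufficiently large absolute integer. All constants in $O(\cdot)$ in Sections 2--5 are absolute and independent of $C_0$. Put
$$N=(C_0d)^4,\qquad M=N^8,\qquad \eta=e^{-\sqrt N},$$
and, for $0\le i\le2d$,
$$b_i=\frac32+\frac i{4d},\qquad \sigma_i=1-\frac i{4d},\qquad A_i=N^{15i}.$$
Then $b_{2d}=2$, $\sigma_{2d}=1/2$, $A_{2d}\,\eta\le N^{-20}$ and $b_i+O(1/N)\le b_{i+1}$.

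An \textit{$i$-system} consists of a Euclidean space $X$ of dimension at most $d+1$, a sequence $(v_t)_{t\in I}$ in $X$, and functions $V,F\colon X\to\R$ with the following properties.
\begin{enumerate}
\item[(S1)] For all $t\in I$, $x\in X$ and real $h$ with $|h|\le12$,
$$|v_t|\le\sigma_i,\qquad V(x+hv_t)+V(x-hv_t)-2V(x)\le\sigma_i.$$
\item[(S2)] $V$ is $\sigma_iN$-Lipschitz and grows at least linearly at infinity.
\item[(S3)] $F$ is non-negative, convex and $1$-Lipschitz, and $\{F\le3\}$ has diameter at most $\sigma_iN$.
\end{enumerate}
An $i$-system is also a $j$-system for $j<i$. We write $\mu$ for the probability measure on $X$ with density proportional to $e^{-V}$ (a point mass if $X=\{0\}$). The \textit{defect} of the system is
$$\kappa=\eta+\int F\,d\mu.$$
Our aim is to show that a small defect guarantees a trapping strategy, whatever the length of $I$.

\section{Convex costs}

In this section and the next, an $i$-system is fixed. A \textit{cost} is a non-negative convex Lipschitz function on $X$; its Lipschitz constant will play no role. We describe two operations on costs that do not increase the integral. The first corresponds to one round of the game.

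\begin{lem}\label{lem:step}
If $\phi$ is a cost and $t\in I$, then
$$T_t\phi(x)=\min_{|u|\le3/2}\ \max_{|\xi|\le1}\ \phi\big(x+(u+\xi)v_t\big)$$
is a cost, and $\int T_t\phi\,d\mu\le\int\phi\,d\mu$.
\end{lem}

\begin{proof}
The inner maximum is jointly convex in $(x,u)$ and uniformly Lipschitz in $x$, so $T_t\phi$ is a cost. We may assume $v_t\ne0$ and prove the inequality on each line $s\mapsto x+sv_t$. Let $f$ and $Tf$ be the restrictions of $\phi$ and $T_t\phi$ to the line, and let $\rho$ be the conditional density of $\mu$. By (S1) and the inequality of arithmetic and geometric means,
$$\rho(s+h)+\rho(s-h)\ge2e^{-1/2}\rho(s)\ge\rho(s)\qquad(h=3,6,9,12).$$
Hence every interval of length $3$ has probability at most $1/5$.

If $f$ is monotone, then $Tf\le f$. Otherwise choose $a$ with $f(a-1)=f(a+1)$, and put $\Delta=f(a+1)-\min f$. For $|s-a|\le3/2$, the control $u=a-s$ gives $Tf(s)\le f(s)+\Delta$. To the right of $a+1$ the slope of $f$ is at least $\Delta/2$. So for $s\ge a+3/2$, the control $u=-3/2$ gives
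$$Tf(s)\le f(s-1/2)\le f(s)-\Delta/4.$$
The case $s\le a-3/2$ is symmetric. Therefore
$$\int(Tf-f)\rho\le\frac15\,\Delta-\frac45\cdot\frac\Delta4=0.\qedhere$$
\end{proof}

The second operation deals with a small displacement which we cannot prescribe, but which we can confine to a half-space of our choice.

\begin{lem}\label{lem:drift}
Let $D\subseteq2(d+1)N^{-5}B_X$ be a non-empty compact convex set with $D=-D$. For every cost $\phi$ there is a cost $\psi$ with $\int\psi\,d\mu\le\int\phi\,d\mu$ and the following property. For each $x\in X$ there are $w\in N^{-1}D$ and a linear functional $g$ on $X$ such that
$$\phi(x+w+y)\le\psi(x)\qquad\text{whenever } y\in3ND \text{ and } g(y)\le0.$$
\end{lem}

\begin{proof}
Let $m$ be the dimension of the span of $D$. If $m=0$, take $\psi=\phi$. Otherwise choose $w_1,\ldots,w_m\in D$ spanning a parallelepiped of maximal volume, and put $h_j=3Nmw_j$. By Cramer's rule, every $y\in3ND$ has the form $\frac1m\sum_j\lambda_jh_j$, where $|\lambda_j|\le1$ and $\lambda_j$ is linear in $y$. With $\alpha=1/(3N^2m)$, define the cost
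$$\psi(x)=\frac1m\sum_{j=1}^m\ \min_{|s|\le\alpha}\frac{\phi(x+(s+1)h_j)+\phi(x+(s-1)h_j)}2.$$
Given $x$, let $s_j$ attain the $j$th minimum, and put $w=\frac1m\sum_js_jh_j\in N^{-1}D$. By convexity,
\begin{align*}
\phi(x+w+y)&\le\frac1m\sum_j\phi\big(x+(s_j+\lambda_j)h_j\big)\\
&\le\psi(x)+\frac1{2m}\sum_j\lambda_j\Big(\phi(x+(s_j+1)h_j)-\phi(x+(s_j-1)h_j)\Big).
\end{align*}
The last sum is linear in $y$, and we take it as $g(y)$.

It remains to bound the integral. Fix $j$, write $h=h_j$, and put
$$\pi_\pm(x)=\tfrac12\min\big\{1,e^{V(x)-V(x\pm2h)}\big\},\qquad \pi_0=1-\pi_+-\pi_-.$$
We have $2N|h|\le12m(d+1)N^{-3}\le\alpha$, so (S2) gives $(1-\alpha)/2\le\pi_\pm\le1/2$. Thus $s=2(\pi_+-\pi_-)$ satisfies $|s|\le\alpha$. The point $x+(s\pm1)h$ is the convex combination of $x+2h$, $x-2h$ and $x$ with weights $\pi_+\pm\frac14$, $\pi_-\mp\frac14$ and $\pi_0$. Hence the $j$th minimum is at most
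$$\pi_+(x)\phi(x+2h)+\pi_-(x)\phi(x-2h)+\pi_0(x)\phi(x).$$
This function has the same $\mu$-integral as $\phi$, because
$$\pi_+(x)e^{-V(x)}=\pi_-(x+2h)e^{-V(x+2h)}.\qedhere$$
\end{proof}

\section{Flat intervals}\label{sec:flat}

For $0\le k\le d$ put $\delta_k=(d+1-k)N^{-5}$. An interval $J$ is \textit{$k$-flat} if there is a $k$-dimensional subspace $E\subseteq X$ such that
$$\dist(\Sigma z,E)\le\delta_k[z]\qquad(z\in\R^J).$$
Suppose in this section that $I$ is $k$-flat. Fix such an $E$, and let $P$ be the orthogonal projection onto it. Define $[z]_E$ in the same way as $[z]$, with $Pv_t$ in place of $v_t$. Flatness gives $[z]\le[z]_E+\delta_k[z]$. Therefore, for all $z\in\R^I$ and all subintervals $J$,
\begin{equation}\label{eq:flat}
[z]_E\le[z]\le2[z]_E,\qquad |\Sigma_Jz-P\Sigma_Jz|\le2\delta_k[z]_E\le N^{-4}[z]_E.
\end{equation}

Call $z$ a \textit{loop} if $P\Sigma z=0$, and set
$$D(J)=\{\Sigma z:\ z\in\R^J\text{ is a loop and }[z]_E\le1\}.$$
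This is a symmetric compact convex subset of $2\delta_kB_X$. If loops with $[\,\cdot\,]_E\le1$ are supported on disjoint intervals, then their sum has $[\,\cdot\,]_E\le2$. Indeed, at most two of them contribute to any projected interval sum.

For the rest of the section let $k\ge1$. An interval $J$ is \textit{full} if the set $\{P\Sigma z: z\in\R^J,\ [z]\le1\}$ contains $E\cap N^{-5}B_X$. If $J$ is not full, separation gives a unit vector $e\in E$ with
\begin{equation}\label{eq:thin}
|\langle e,\Sigma z\rangle|\le N^{-5}[z]\qquad(z\in\R^J).
\end{equation}
In that case $J$ is $(k-1)$-flat, with the subspace $E\cap e^\perp$.

Starting from the left end of $I$, repeatedly cut off the shortest full initial interval, for as long as one exists. Call these intervals \textit{blocks}. Group them from the left into \textit{zones} $Z_1,\ldots,Z_\nu$ of $M$ consecutive blocks each, until fewer than $M$ blocks are left. Let $Z_{\nu+1}$ be the rest of $I$. A block without its last index is not full. So each of $Z_1,\ldots,Z_{\nu+1}$ splits into at most $2M$ intervals that are single indices or are not full.

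For a block $J$, lifting an orthonormal basis of $E$ gives a linear map $\Gamma_J\colon E\to\R^J$ with $P\Sigma\Gamma_Je=e$ and $[\Gamma_Je]\le N^6|e|$. For a zone $Z$, let $\Gamma_Z$ be the average of the maps $\Gamma_J$ over its blocks, and let $\Lambda_Z=\Sigma\Gamma_Z$. Then $[\Gamma_Ze]_E\le(1+2N^6/M)|e|$, and so, by \eqref{eq:flat},
\begin{equation}\label{eq:lift}
[\Gamma_Ze]_E\le2|e|,\qquad P\Lambda_Ze=e,\qquad|\Lambda_Ze-e|\le2N^{-4}|e|.
\end{equation}

A zone gives us enough time to pass from one strategy to another. We call this \textit{splicing}.

\begin{lem}\label{lem:splice}
Let $Z$ be a zone, let $b\le3$, and let $x'-x\in\Lambda_ZE$. Take $b$-trapping strategies on $Z$ from $x$ and from $x'$, with plays $\zeta$ and $\zeta'$. Then there is a $(b+O(1/N))$-trapping strategy on $Z$ from $x$ whose play $\zeta''$ satisfies
$$(x+\Sigma\zeta'')-(x'+\Sigma\zeta')\in O(N)\,D(Z).$$
Moreover, $\zeta''$ is the image of $(\zeta,\zeta',x'-x)$ under a linear map that does not depend on the two strategies.
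\end{lem}

\begin{proof}
Let $x_t$ and $x'_t$ be the positions of the two plays. Let $J_1,\ldots,J_M$ be the blocks of $Z$, and let $e_j$ be the value of $P(x'_t-x_t)$ just before $J_j$ begins. By (S3), $|e_j|\le N$. On $J_j$ put
$$\zeta''=\Big(1-\frac jM\Big)\zeta+\frac jM\,\zeta'+\frac1M\,\Gamma_{J_j}e_j.$$
The last term is known before $J_j$ begins, and has $[\,\cdot\,]\le N^7/M=1/N$. So this defines a strategy with controls at most $b+1/N$ in absolute value. Let $x''_t$ be its positions. For $t\in J_j$ put
$$\bar x_t=\Big(1-\frac jM\Big)x_t+\frac jM\,x'_t\in\{F\le b\}.$$
By induction on $j$, we have $Px''_t=P\bar x_t$ at the end of each block. Within a block, $|Px''_t-P\bar x_t|\le1/N$.

It follows from (S3) that $\zeta$, $\zeta'$ and $\zeta''$ all have $[\,\cdot\,]_E=O(N)$. Also $x'-x=\Lambda_Ze_1$. By \eqref{eq:flat} and \eqref{eq:lift}, the components of $x_t-x$, $x'_t-x$ and $x''_t-x$ orthogonal to $E$ are $O(N^{-3})$. Hence $|x''_t-\bar x_t|=O(1/N)$, and $F(x''_t)\le b+O(1/N)$.

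Finally, $\zeta''-\zeta'-\Gamma_Ze_1$ is a loop on $Z$ with $[\,\cdot\,]_E=O(N)$. Its image under $\Sigma$ is $(x+\Sigma\zeta'')-(x'+\Sigma\zeta')$.
\end{proof}

In most zones, the error made by splicing can be cancelled later almost exactly. To make this precise, put
$$Q_j=\eta B_X+D(Z_j)+\ldots+D(Z_\nu),\qquad Q_{\nu+1}=\eta B_X,$$
and call the zone $Z_j$ \textit{light} if $D(Z_j)\subseteq N^{-2}Q_{j+1}$.

\begin{lem}\label{lem:light}
At most $N^3$ zones are not light. If $Z$ is light and $y\in O(N)D(Z)$, then there is $z\in\R^I$, supported after $Z$, with $[z]=O(1/N)$ and $|y+\Sigma z|\le\eta$.
\end{lem}

\begin{proof}
By \eqref{eq:flat} and the remark on sums of loops, $Q_1\subseteq B_X$. Suppose that $Z_j$ is not light, and take $w\in D(Z_j)$ with $N^2w\notin Q_{j+1}$. Since $Q_{j+1}$ is symmetric and convex, its chords parallel to $w$ have length at most $2N^2|w|$. Adding the segment from $-w$ to $w$ lengthens each of them by $2|w|$. Hence $\vol Q_j\ge(1+N^{-2})\vol Q_{j+1}$. The number of such $j$ is therefore at most
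$$2N^2(d+1)\log(1/\eta)\le N^3.$$

If $Z=Z_j$ is light, then $-y\in O(1/N)Q_{j+1}$. Write $-y$ as a sum according to the definition of $Q_{j+1}$, and let $z$ be the sum of the corresponding loops.
\end{proof}

\section{Trapping strategies of arbitrary length}

Let $\phi$ and $\psi$ be costs. We say that $\psi$ \textit{leads to $\phi$ on $J$ with parameters $(b,r)$} if the following holds. From every $x$ with $\psi(x)\le1$ there is a $b$-trapping strategy on $J$, all of whose plays end within distance $r$ of the set $\{\phi\le\psi(x)\}$.

\begin{lem}\label{lem:main}
The statement $\mathbf H_k$ below holds for $0\le k\le d$, and the statement $\mathbf G_k$ holds for $0\le k<d$.
\begin{enumerate}
\item[$\mathbf H_k$.] Take a $2k$-system with $\dim X=k$ and $\kappa\le1/A_{2k}$. For every linear functional $c$ on $\R^I$ there is a $b_{2k}$-trapping strategy on $I$ from the barycenter of $\mu$, all of whose plays satisfy $c(\zeta)\le0$.
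\item[$\mathbf G_k$.] Take a $(2k+1)$-system in which $I$ is $k$-flat. For every cost $\phi$ there is a cost $\psi$ with
$$\int\psi\,d\mu\le\int\phi\,d\mu+A_{2k+1}\kappa$$
that leads to $\phi$ on $I$ with parameters $(b_{2k+1},A_{2k+1}\eta)$.
\end{enumerate}
\end{lem}

We prove these in the order $\mathbf H_0,\mathbf G_0,\mathbf H_1,\ldots,\mathbf H_d$. For $\mathbf H_0$, all positions are $0$ and $F(0)\le1$. If $c(z)=\sum c_tz_t$, the controls $u_t=-\operatorname{sign}c_t$ give $c_t\zeta_t\le0$ for every $t$, as required. The inductive steps use the following lemma.

\begin{lem}\label{lem:short}
Let $1\le k\le d$ and assume $\mathbf G_{k-1}$. In a $(2k-1)$-system, suppose that $J$ splits into $m$ intervals, $1\le m\le N^{12}$, each of which is $(k-1)$-flat or a single index. For every cost $\phi$ there is a cost $\psi$ with
$$\int\psi\,d\mu\le\int\phi\,d\mu+mA_{2k-1}\kappa$$
that leads to $\phi$ on $J$ with parameters $(b_{2k-1}+1/N,\ mA_{2k-1}\eta)$.
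\end{lem}

\begin{proof}
The conclusion of $\mathbf G_{k-1}$ also holds for a single index $t$. Indeed, $F+T_t(\phi+F)$ leads to $\phi$ with parameters $(3/2,0)$, and its integral is at most $\int\phi\,d\mu+2\kappa$ by Lemma \ref{lem:step}.

Apply this conclusion to the $m$ intervals from right to left, obtaining costs $\phi=\psi_m,\psi_{m-1},\ldots,\psi_0=\psi$. Now play from left to right, starting at a point $x$ with $\psi(x)\le1$. After the $j$th interval, choose a point of $\{\psi_j\le\psi(x)\}$ within $A_{2k-1}\eta$ of the end of the current play, and continue with the strategy from that point. The true position differs from the position of the current play by at most $mA_{2k-1}\eta\le1/N$.
\end{proof}

\begin{proof}[Proof of $\mathbf H_k$ for $k\ge1$, assuming $\mathbf G_{k-1}$]
Let $\bar x$ be the barycenter of $\mu$. Since $F(\bar x)\le\kappa\le1$, we may assume that $I$ is non-empty. Use the decomposition of Section \ref{sec:flat} with $E=X$. The \textit{windows} are the intervals $W_j=Z_j\cup Z_{j+1}$, $1\le j\le\nu$. If $\nu=0$, the only window is $I$.

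We claim that, for each window $W$ and each linear functional $f(z)=\sum f_tz_t$ on $\R^W$, there is a $(b_{2k-1}+2/N)$-trapping strategy on $W$ from $\bar x$ whose plays satisfy $f(\zeta)\le0$.

It suffices to treat $f\ne0$. Scale $f$ so that its maximum on $\{[z]\le1\}$ is $N^{-5}$, attained at $z^*$. Then $|f_t|\le N^{-5}$. On $X\oplus\R$ define
$$\hat v_t=(v_t,f_t),\qquad\hat V(x,s)=V(x)+|s|,\qquad\hat F(x,s)=\max\{F(x),|s|-\sqrt N\}.$$
The bounds in (S1) grow by at most $24N^{-5}$, the Lipschitz constant in (S2) by at most $1$, and the diameter in (S3) by at most $2\sqrt N+6$. So this is a $(2k-1)$-system on $W$. Its measure $\hat\mu$ is the product of $\mu$ and $\frac12e^{-|s|}ds$, and its defect is at most $\kappa+\eta\le2\kappa$.

A subinterval of $W$ that was not full is $(k-1)$-flat in the new system, with the subspace $e^\perp\times\{0\}$. This follows from \eqref{eq:thin}, from the scaling of $f$ and from $2N^{-5}\le\delta_{k-1}$, since passing to the new system does not decrease $[z]$. We may therefore apply Lemma \ref{lem:short} on $W$, with $m\le4M$, to the cost
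$$\phi(x,s)=\frac{\max\{s+\sqrt N,0\}}{2\sqrt N}.$$
Here $\int\phi\,d\hat\mu\le\frac12+\eta$ and $A_{2k-1}\kappa\le N^{-15}$. By Jensen's inequality, the resulting cost satisfies
$$\psi(\bar x,0)\le\int\psi\,d\hat\mu\le\tfrac12+O(N^{-7}).$$
We obtain a $(b_{2k-1}+1/N)$-trapping strategy from $(\bar x,0)$ whose plays end within $O(N^{-7})$ of $\{\phi\le\frac12+O(N^{-7})\}$. The last coordinate of the final position is $f(\zeta)$. Hence $f(\zeta)\le O(N^{-13/2})\le N^{-6}$. Regard this as a strategy in $X$, and subtract $z^*/N$ from its controls. This lowers $f(\zeta)$ by $N^{-6}$, and (T2) proves the claim.

If $\nu=0$ we are done. Otherwise, suppose that we have a $(b_{2k-1}+2/N)$-trapping strategy from $\bar x$ on each $W_j$, with play $\zeta^{(j)}$. Follow the first on $Z_1$. On $Z_j$, for $2\le j\le\nu$, splice from the continuation of the $(j-1)$th to the $j$th. Follow the last on $Z_{\nu+1}$. Since $E=X$, we have $\Lambda_{Z_j}E=X$ and $D(Z_j)=\{0\}$. So every splice is allowed, and ends exactly at the position of the new strategy. The errors in $b$ thus do not accumulate, and the combined strategy is $(b_{2k-1}+O(1/N))$-trapping, hence $b_{2k}$-trapping.

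In the splice on $Z_j$, the difference of the starting points is $-\Sigma_{Z_{j-1}}\zeta^{(j-1)}$. So the combined play is $\zeta=\sum_jR_j\zeta^{(j)}$, for linear maps $R_j$ that do not depend on the strategies. Choose the $j$th strategy by the claim, with $f=c\circ R_j$. Then $c(\zeta)\le0$.
\end{proof}

\begin{proof}[Proof of $\mathbf G_k$, assuming $\mathbf H_k$ and, if $k\ge1$, $\mathbf G_{k-1}$]
We may assume $A_{2k}\kappa\le1$, since otherwise $\psi\equiv2$ works. We use the notation of Section \ref{sec:flat}.

\medskip\noindent{\bf Step 1: cutting the interval.}
Let $k\ge1$. If there are fewer than two light zones, then there are at most $N^3+1$ zones, and Lemma \ref{lem:short} applied to $I$ finishes the proof. Otherwise let $Z$ and $Z'$ be the first and the last light zone. Split $I$ into consecutive intervals $I_-,I_0,I_+$, where $I_0$ begins with $Z$ and $I_+$ begins with $Z'$. By Lemma \ref{lem:light} and the inequality $2M(N^3+2)\le N^{12}$, Lemma \ref{lem:short} applies to each of $I_-$, $Z$ and $I_+$.

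If $k=0$, let $I_0=I$, let $I_-,I_+,Z,Z'$ be empty, and let all maps $\Gamma$ and $\Lambda$ be zero. In this case each use of Lemma \ref{lem:short} below is understood to return the given cost, with no loss and no error. The splices and their corrections are omitted.

In both cases put $I^*=I_0\cup Z'$ and $E'=\Lambda_ZE$.

\medskip\noindent{\bf Step 2: starting points for $I^*$.}
For $t\in I^*$ let $v'_t=\Lambda_ZPv_t\in E'$. By \eqref{eq:flat} and \eqref{eq:lift}, $|v'_t-v_t|\le3N^{-4}$. Replacing $v_t$ by $v'_t$ therefore changes the quantities in (S1) by $O(N^{-3})$. So each coset $x+E'$, with any choice of origin, with the vectors $v'_t$ and with the restrictions of $V$ and $F$, is a $2k$-system of dimension $k$. Its measure is the conditional measure of $\mu$ on the coset. Let $\beta(x)$ be its barycenter and $\kappa(x)$ its defect. Then
$$\int\kappa(x)\,d\mu(x)=\kappa,\qquad F(\beta(x))\le\kappa(x).$$

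Let $\mathcal C$ be the set of points $a\in X$ with the following property. For every linear functional $c$ on $\R^{I^*}$ there is a strategy on $I^*$ that is $b_{2k}$-trapping from $a$ \textit{for the vectors $v'_t$}, and whose plays satisfy $c(\zeta)\le0$. This set lies in $\{F\le2\}$, and it is convex by (T1). By $\mathbf H_k$, it contains $\beta(x)$ whenever $A_{2k}\kappa(x)\le1$. In particular, it is non-empty.

If $a\in\mathcal C$ and $x\in X$, then $F\le3$ at the point $a+(x-a)/(1+F(x))$, by convexity. So $|x-a|\le N(1+F(x))$ by (S3). Thus, when $A_{2k}\kappa(x)>1$,
$$\dist(\beta(x),\mathcal C)\le N(1+\kappa(x))\le2NA_{2k}\kappa(x).$$
For the other $x$ the distance is zero. Therefore
\begin{equation}\label{eq:centers}
\int\dist(\beta(x),\mathcal C)\,d\mu(x)\le2NA_{2k}\kappa.
\end{equation}

\medskip\noindent{\bf Step 3: the cost $\psi$.}
Apply Lemma \ref{lem:short} to $\phi$ on $I_+$, obtaining $\phi_+$, and to the zero cost on $Z$, obtaining $\chi$. Apply Lemma \ref{lem:drift} to $\phi_+$ and $D=D(I^*)$, obtaining $\phi_0$. Define the cost
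$$\phi_-(x)=\chi(x)+\min_{a\in x+E'}\big(\phi_0(a)+N\dist(a,\mathcal C)\big).$$
The minimum is attained, since $\mathcal C$ is bounded. Finally, apply Lemma \ref{lem:short} to $\phi_-$ on $I_-$, obtaining $\psi$.

To bound the integral, take $a=\beta(x)$ in the minimum. Jensen's inequality on each coset gives $\int\phi_0(\beta(x))\,d\mu\le\int\phi_0\,d\mu$. Each use of Lemma \ref{lem:short} adds at most $N^{-3}A_{2k}\kappa$. Hence, by \eqref{eq:centers},
$$\int\psi\,d\mu\le\int\phi\,d\mu+(3N^{-3}+2N^2)A_{2k}\kappa\le\int\phi\,d\mu+A_{2k+1}\kappa.$$

\medskip\noindent{\bf Step 4: the strategy.}
Start at a point where $\psi$ has a value $\lambda\le1$. On $I_-$ play the strategy of Lemma \ref{lem:short}. We arrive within $N^{-3}A_{2k}\eta$ of a point $x$ with $\phi_-(x)\le\lambda$, and continue as if we were at $x$. Since costs are non-negative, $\chi(x)\le1$, and there is $a\in x+E'$ with
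$$\phi_0(a)\le\lambda,\qquad\dist(a,\mathcal C)\le1/N.$$
Let $w$ and $g$ be given by Lemma \ref{lem:drift} at $a$. We combine three strategies.

The \textit{first} is the strategy on $Z$ from $x$ that is provided by $\chi(x)\le1$.

To define the \textit{second}, consider the linear map
$$y(\zeta)=\Sigma_{I_0}\zeta-\Lambda_{Z'}P\Sigma_{I_0}\zeta\qquad(\zeta\in\R^{I^*}).$$
Choose a point of $\mathcal C$ within $2/N$ of $a$, and take its strategy on $I^*$ for the functional $c=g\circ y$. Let $\zeta$ be its play. Since $Pv'_t=Pv_t$, (S3) gives $[\zeta]_E\le N$. By \eqref{eq:flat} and \eqref{eq:lift}, each interval sum $\sum_{t\in J}\zeta_tv'_t=\Lambda_ZP\Sigma_J\zeta$ is within $O(N^{-3})$ of $\Sigma_J\zeta$. So the second strategy is $(b_{2k}+O(1/N))$-trapping from $a$ for the original vectors.

The vector $y=y(\zeta)$ is known at the end of $I_0$. It is the image under $\Sigma$ of the loop $\zeta|_{I_0}-\Gamma_{Z'}P\Sigma_{I_0}\zeta$, so $y\in3ND(I^*)$ by \eqref{eq:lift}. Also $g(y)\le0$. Therefore
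$$\phi_+(a+w+y)\le\phi_0(a)\le\lambda.$$
The \textit{third} strategy is the one on $I_+$ provided by this inequality, but started at $a+y$ instead of $a+w+y$. As $|w|\le N^{-5}$, it too is $(b_{2k}+O(1/N))$-trapping.

On $Z$, splice from the first strategy to the second. This is allowed because $a-x\in\Lambda_ZE$. Follow the second until $Z'$ begins. Its position $a+\Sigma_{I_0}\zeta$ then differs from $a+y$ by an element of $\Lambda_{Z'}E$. So on $Z'$ we can splice from the second strategy to the third, and then follow the third to the end. The two splices translate all later positions by vectors
$$y_1\in O(N)D(Z),\qquad y_2\in O(N)D(Z'),$$
both of length $O(N^{-3})$.

Now add three corrections to the controls. One is a loop on $I^*$ with sum $w$, which is known before $I^*$ begins. The other two are given by Lemma \ref{lem:light} for $y_1$ and $y_2$. They are known at the ends of $Z$ and $Z'$ respectively, and are supported after these zones. All three corrections have $[\,\cdot\,]=O(1/N)$. By (T2), the resulting strategy on $I$ is $(b_{2k}+O(1/N))$-trapping, hence $b_{2k+1}$-trapping.

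Its final position is within $N^{-3}A_{2k}\eta+2\eta$ of the point at which the third strategy ends when started at $a+w+y$. That point is within $N^{-3}A_{2k}\eta$ of $\{\phi\le\lambda\}$. The total error is less than $A_{2k+1}\eta$. This proves $\mathbf G_k$, and completes the proof of Lemma \ref{lem:main}.
\end{proof}

\section{Smooth norms}

It remains to construct a system of small defect from a smooth norm.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Since $SS(L)\le2d-1$ by \cite{BG}, we may assume $K\le d$. Let $v_1,\ldots,v_n\in B$. By John's theorem, there is a Euclidean norm on $X=L$ with $2|x|\le\|x\|\le2\sqrt d\,|x|$. Put
$$m=32d\log N,\qquad R=48Km^{1/q},$$
$$V(x)=m\Big(1+\frac{\|x\|^q}{R^q}\Big)^{1/q},\qquad F(x)=\frac{\max\{\|x\|-4R,0\}}{2\sqrt d}.$$

We check that this is a $2d$-system. Clearly $|v_t|\le1/2$. The function $s^{1/q}$ is increasing, concave and $1$-Lipschitz on $[1,\infty)$. So for $\|y\|\le12$, inequality \eqref{eq:smooth} gives
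$$V(x+y)+V(x-y)-2V(x)\le\frac{2mK^q\|y\|^q}{R^q}\le2\cdot4^{-q}\le\frac12.$$
This is (S1). The Euclidean Lipschitz constant of $V$ is at most $2\sqrt d\,m/R\le N/2$, and $V(x)\ge m\|x\|/R$, so (S2) holds. Since $R\le48dm$, the Euclidean diameter of $\{F\le3\}$ is at most $4R+6\sqrt d\le N/2$, so (S3) holds.

Next we bound the defect. On $RB$ we have $V\le2m$, so $\int e^{-V}\ge e^{-2m}\vol(RB)$. Integrating over the level sets of $s=\|x\|/R$, and using $s^d\le e^{ds}$, we get
$$\int F\,d\mu\le e^{2m}Rd\int_4^\infty s^de^{-ms}\,ds\le Re^{4d-2m}\le Re^{-m}\le N^{1-32d}.$$
Hence $\kappa\le N^{-30d}=1/A_{2d}$.

As $V$ is even, the barycenter of $\mu$ is $0$. Statement $\mathbf H_d$, with $c=0$, gives a $2$-trapping strategy from $0$. By Lemma \ref{lem:signs}, there are signs for which every partial sum has norm at most $4R+4\sqrt d\le5R$. Since $\log N=4\log(C_0d)$, this is at most $CK(d\log d)^{1/q}$ for an absolute constant $C$.
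\end{proof}

We now deduce the upper bound in Theorem \ref{thm:max}. For $2\le r<\infty$, the $\ell_r$ norm satisfies
$$\|x+y\|_r^2+\|x-y\|_r^2\le2\|x\|_r^2+2(r-1)\|y\|_r^2;$$
see Ball, Carlen and Lieb \cite{BCL}. So Theorem \ref{thm:smooth} gives $SS(\ell_r^d)\le C\sqrt{rd\log d}$. This settles the case $p\le\max\{2,\log d\}$. For larger $p$, including $p=\infty$, take $r=\max\{2,\log d\}$. Then $\|x\|_p\le\|x\|_r\le e\|x\|_p$ on $\R^d$, and hence
$$SS(\ell_p^d)\le e\,SS(\ell_r^d)=O(\sqrt d\log d).$$
The bound on the Steinitz constant follows from Chobanyan's inequality.

\section{Lower bound on $SS(\ell_p^d)$}\label{sec:lower}

We finish with the standard example. Let $n$ be a power of $2$ with $d/2<n\le d$, and let $h_1,\ldots,h_n\in\{-1,1\}^n\subset\R^d$ be the columns of a Hadamard matrix. The vectors $n^{-1/p}h_t$ have $\ell_p$ norm $1$. By orthogonality, every signed sum of the $h_t$ has Euclidean norm $n$. So for $2\le p\le\infty$ and any signs,
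$$\Big\|\sum_{t=1}^n\varepsilon_tn^{-1/p}h_t\Big\|_p\ge n^{-1/p}\cdot n^{1/p-1/2}\cdot n=\sqrt n\ge\sqrt{d/2}.$$
This completes the proof of Theorem \ref{thm:max}.

\end{document}
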